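\documentclass[12pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\inv}{\mathrm{inv}}
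\newcommand{\IC}{\mathrm{IC}}
\newcommand{\kk}{\Bbbk}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ht}{\tilde H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sH}{\mathsf H}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sk}{\mathsf k}
\newcommand{\pH}{{}^p\mathcal H}
\newcommand{\smu}{s_{\boldsymbol\mu'}}

\title{Mixed Hodge polynomials of character varieties for punctured non-orientable surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the mixed Hodge numbers of the intersection cohomology of generic $\GL_n$ character stacks of punctured non-orientable surfaces, twisted by duality. The rank, the number of cross-caps and the Jordan types at the punctures are arbitrary. The answer is given by a new kernel built from Macdonald polynomials. It refines the point count of Letellier and Rodriguez-Villegas, and replaces the formula that Scognamiglio showed to be false. The same proof gives the formula conjectured by Hausel, Letellier and Rodriguez-Villegas, and by Letellier, for orientable surfaces.
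\end{abstract}

\tableofcontents

\section{Introduction}

Consider the connected sum of $r\ge1$ real projective planes, with $k\ge1$ punctures. Its character stacks parametrize rank $n$ local systems on the orientation cover which the deck transformation identifies with their dual. Fix a generic $k$-tuple $(\cC_1,\dots,\cC_k)$ of conjugacy classes of $\GL_n(\mathbb C)$ (Definition \ref{def_generic}), write $D^{-T}$ for the inverse of the transpose of $D$, and set
\[
\cR:=\Big\{(D_i,X_j)\in\GL_n^r\times\prod_{j=1}^k\overline{\cC}_j\ \Big|\ D_1D_1^{-T}\cdots D_rD_r^{-T}X_1\cdots X_k=1\Big\}.
\]
An element $g\in\GL_n$ acts by $D_i\mapsto gD_ig^T$ and $X_j\mapsto gX_jg^{-1}$. The character stack is $\fM:=[\cR/\GL_n]$. When it is not empty, its dimension is
\[
d:=(r-2)n^2+1+\sum_j\dim\cC_j .
\]
For odd $n$ the stabilizers are finite, and $\fM$ has the same intersection cohomology as the affine variety $\cR/\!/\GL_n$. For even $n$ stabilizers of positive dimension can occur. Our aim is the mixed Hodge series
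\[
IH_c(\fM;q,v):=\sum_{i,m}\dim\mathrm{gr}^W_{2m}IH^i_c(\fM)\,q^mv^i .
\]
For semisimple classes $\fM$ is smooth, and this is the series of ordinary compactly supported cohomology.

\subsection{Mixed Hodge polynomials: state of the art}

\subsubsection{Orientable surfaces}
Hausel and Rodriguez-Villegas \cite{HRV} conjectured a formula for the mixed Hodge polynomial when there is one puncture with central monodromy. With Letellier \cite{HLRV} they extended it to generic semisimple classes, using Macdonald polynomials. Letellier \cite{Let} extended it to intersection cohomology and all Jordan types. Each of these articles proves the specialization $v=-1$ by counting points. The specialization $q=1$ is due to Schiffmann \cite{Sch} and Mellit \cite{Mel} for semisimple classes, and to Ballandras \cite{Bal} for all Jordan types. Schiffmann and Vasserot \cite{SV} recently computed the pure part for central monodromy. These last results go through Higgs bundles.

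\subsubsection{Non-orientable surfaces}
Letellier and Rodriguez-Villegas \cite{LRV} counted the points of $\fM$ for semisimple classes. The result is that of an orientable surface of genus $r/2$. This suggests putting $2g=r$ in the two-variable formula of \cite{HLRV}. Scognamiglio \cite{Sco} showed that the formula so obtained already fails for the Klein bottle. For real curves with real points, $E$-polynomials were computed by Baird and Wong \cite{BW}. That case is not treated here.

Non-Abelian Hodge theory relates $\fM$ to a \emph{real} locus in a moduli space of Higgs bundles. The purity on which \cite{Sch,Mel,Bal} rely is therefore not available.

\subsection{Intersection cohomology for punctured non-orientable surfaces}

\subsubsection{Mixed Hodge series}
For a partition $\lambda$, let $a$ and $l$ be the arm and leg lengths of a box, and let $o(\lambda)$ be the number of odd parts. With products over the boxes of $\lambda$, put
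\[
\eta_\lambda:=\prod(w^{2a+1}-z^{2l+1}),\qquad
\mathcal H^r_\lambda:=\frac{z^{o(\lambda)}\,\eta_\lambda^{\,r-1}}{\prod_{a\text{ odd}}(w^{2a+2}-z^{2l})\prod_{a\text{ even}}(w^{2a}-z^{2l+2})}.
\]
Let $\Ht_\lambda$ be the modified Macdonald polynomials and
\[
\Omega_r:=\sum_\lambda\mathcal H^r_\lambda\prod_{j=1}^k\Ht_\lambda[X_j;w^2,z^2].
\]
Let $\Omega_r^{\rm ev}$ be the same sum restricted to $o(\lambda)=0$. The \emph{non-orientable kernel} is
\begin{equation}\label{eq_kernel}
\mathbb H^r(z,w):=(z^{-1}-z)\big(\Log\Omega_r+(zw-1)\Log\Omega_r^{\rm ev}\big).
\end{equation}
The second term does not contribute in odd rank. Let $\sigma_{j,i}$ be the distinct eigenvalues of $\cC_j$, let $\mu^{j,i}$ be their Jordan types, and put $\smu:=\prod_{j,i}s_{(\mu^{j,i})'}[X_j]$.

\begin{theorem}\label{th_main}
For all $n,r,k\ge1$ and every generic $k$-tuple of conjugacy classes, $IH_c^*(\fM)$ is of Hodge--Tate type and
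\[
IH_c(\fM;q,v)=(-v\sqrt q)^{d}\Big\langle\smu,\ \mathbb H^r\Big(\frac1{\sqrt q},-v\sqrt q\Big)\Big\rangle .
\]
For even $n$ the right-hand side is expanded in powers of $v^{-1}$.
\end{theorem}

In particular the mixed Hodge numbers do not depend on the generic eigenvalues. Compared with the orientable kernel below, $\mathcal H^r_\lambda$ has lost half of the denominator and one factor $\eta_\lambda$. These losses cancel at $zw=1$, so point counting does not see them.

\subsubsection{The orientable case}
The proof determines the contribution of a handle on the way to that of a cross-cap. It therefore also gives the formula conjectured in \cite{HRV,HLRV,Let}.

\begin{theorem}\label{th_orientable}
Let $\mathcal M$ be the character variety of an orientable surface of genus $g$, with monodromies in $\overline\cC_1,\dots,\overline\cC_k$ for a generic tuple. Let $d'=(2g-2)n^2+2+\sum\dim\cC_j$. Then $IH_c^*(\mathcal M)$ is of Hodge--Tate type and
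\[
IH_c(\mathcal M;q,v)=(v\sqrt q)^{d'}\Big\langle\smu,\ \mathbb H^{HLV}\Big(\frac1{\sqrt q},-v\sqrt q\Big)\Big\rangle,
\]
where
\[
\mathbb H^{HLV}(z,w)=(w^2-1)(1-z^2)\Log\sum_\lambda\frac{\eta_\lambda^{2g}\prod_j\Ht_\lambda[X_j;w^2,z^2]}{\prod(w^{2a+2}-z^{2l})(w^{2a}-z^{2l+2})}.
\]
\end{theorem}

\subsubsection{A cohomological Frobenius formula}
Frobenius' formula writes the number of points of $\cR$ as a sum over the irreducible characters of $\GL_n(\Fq)$. We prove a version of it which keeps the cohomological degree. The intersection cohomology of $\cR$ is the stalk at $1$ of a convolution $K$ on $\GL_n$, with one factor for each cross-cap and each puncture. There are three steps.
\begin{itemize}
\item Each central idempotent of the group algebra is lifted to an idempotent $\one_\lambda$ for convolution. Its endomorphism ring $R$ is a completion of the ring of functions on a chart of a product of Hilbert schemes of points in the plane.
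\item After convolution with $\one_\lambda$, punctures and handles become free $R$-modules. A cross-cap becomes the structure sheaf of the fixed locus of $(x,y)\mapsto(-x,y)$. This follows from Dyck's relation: three cross-caps equal one cross-cap and one handle.
\item No cancellation occurs when the stalk of $K$ is recovered from the $K*\one_\lambda$.
\end{itemize}

The bridge between character sheaves and Hilbert schemes is due to Ho and Li \cite{HL}, building on \cite{Li,BKR,Hai1,Hai2}. We use it only as an equivalence of categories, and do not assume that it is monoidal. The idea that categorified idempotents correspond to torus fixed points comes from Gorsky, Negu\c t and Rasmussen \cite{GNR} and from Elias and Hogancamp \cite{EH}. Describing surfaces by convolution, with a handle as the trace of a diagonal, is the point of view of Ben-Zvi, Gunningham and Nadler \cite{BGN}. The appearance of the Procesi bundle was anticipated by the string-theoretic derivation of the orientable kernel in \cite{CDDP}.

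\subsection{Plan}
Section \ref{sec_background} collects what is needed about Hilbert schemes and character sheaves. Section \ref{sec_char} expresses intersection cohomology as a convolution. Section \ref{sec_idem} constructs the idempotents and identifies the handle and the cross-cap. Section \ref{sec_comp} computes traces of Frobenius and proves the two theorems.

\section{Geometric and combinatorial background}\label{sec_background}

\subsection{Convolution and traces}
Unless $\mathbb C$ is mentioned, varieties are over $\overline{\mathbb F}_q$, of large characteristic $p$. Sheaves have coefficients in $\kk=\overline{\mathbb Q}_\ell$, and $F$ is the Frobenius. Let $G=\GL_n$, with Borel subgroup $B=TU$ and Weyl group $W$. Let $N=\dim U$.

Let $\cD$ be the ind-completion of the dg category of constructible complexes on $G$ equivariant for conjugation. Convolution $K*K'=\mathrm{mult}_!(K\boxtimes K')$ has a unit $\delta$, and there is a natural isomorphism $K*K'\cong K'*K$. The equivariant stalk at the identity is
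\[
Z(K):=R\Gamma(BG,K_1).
\]
It is extended to $\cD$ by colimits, and $Z^*(K)$ is its cohomology.

For a graded vector space $E$ with an action of $F$ put
\[
\ch E:=\sum_i(-v)^i\tr(F,E^i),\qquad z:=q^{-1/2},\qquad w:=q^{1/2}v .
\]
Thus $v=1$ gives the usual trace. The variable $v$ has the opposite sign to that of the introduction until the end of the proof. Some $E^i$ will be infinite dimensional, and their traces are then sums of geometric series in $q$. We identify $\kk$ with $\mathbb C_p$, so that these converge. If a constructible $K$ has trace function $f_K$, then
\begin{equation}\label{eq_Ztrace}
\ch Z^*(K)\big|_{v=1}=\frac{f_K(1)}{\prod_{i=1}^n(1-q^i)}=(-1)^nq^N\frac{f_K(1)}{|G^F|}.
\end{equation}

\subsection{Symmetric functions and Hilbert schemes}\label{sub_hilb}
Notation for symmetric functions is that of \cite{Mac}. The Adams operation $\psi_m$ raises $z$, $w$ and all the variables of the alphabets to the power $m$. We set $\Exp=\exp\sum_m\psi_m/m$, and $\Log$ is its inverse.

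Let $W'=\prod\mathfrak S_{n_i}\subset W$ be a Young subgroup. Its irreducible representations $V_\lambda$ are indexed by multipartitions $\lambda$, which we order by componentwise dominance. Put
\[
\sH:=\prod_i\Hilb^{n_i}(\mathbb A^2_\kk),\qquad\sA:=\kk[x,y]\rtimes W',
\]
where $x=(x_1,\dots,x_n)$ and $y=(y_1,\dots,y_n)$. Let $I_\lambda\in\sH$ be the monomial ideal of $\lambda$, with rows in the $x$ direction. Let $U_\lambda$ be the affine open set on which the monomials of $\lambda$ form a basis of the quotient. We record the torus weights of $x$ and $y$ by $w^2$ and $z^2$.

\begin{theorem}[Haiman \cite{Hai1,Hai2}, Bridgeland--King--Reid \cite{BKR}]\label{th_haiman}
The Procesi bundle $\cP$ on $\sH$ is an $\sA$-module, flat over $\kk[y]$, with $\cP^{W'}=\mathcal O$ and $\cP^\vee\cong\cP\otimes\mathcal O(-1)\otimes\sgn$. The functor $R\Gamma(\cP\otimes-)$ is a torus equivariant derived equivalence from quasi-coherent sheaves to $\sA$-modules, and it sends $\cP^\vee$ to $\sA$. The fibre $\cP_\lambda$ at $I_\lambda$ has character $\Ht_\lambda[X;w^2,z^2]$ on each factor. The cotangent space at $I_\lambda$ has a basis of functions $\alpha_s,\beta_s$ on $U_\lambda$, indexed by the boxes $s$ of $\lambda$, of weights
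\[
\alpha_s:\ w^{2a+2}z^{-2l},\qquad\beta_s:\ w^{-2a}z^{2l+2}.
\]
\end{theorem}

Let $\Lambda\subset\sH$ be the locus of subschemes supported on $y=0$. Let $\Lambda_\lambda$ be the set of points of $\sH$ that tend to $I_\lambda$ when $x$ is scaled to $0$. The next lemma is well known; compare \cite{GS}.

\begin{lemma}\label{lem_cells}
\begin{enumerate}
\item[(a)] $\Lambda$ is the disjoint union of the $\Lambda_\lambda$. Each $\Lambda_\lambda$ is closed in $U_\lambda$. It is an affine space with coordinates $\alpha_s$, and the $\beta_s$ generate its conormal bundle. The chart $U_\lambda$ meets $\Lambda_\nu$ only if $\nu\preceq\lambda$.
\item[(b)] The module $\kk[x]\otimes V_\lambda$, with $y=0$, corresponds to a sheaf supported on $\bigcup_{\nu\succeq\lambda}\Lambda_\nu$. Its restriction to $U_\lambda$ is a line bundle on $\Lambda_\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
An ideal supported at the origin and homogeneous in $x$ is monomial. So the first three assertions of (a) are the Bia\l ynicki-Birula theorem. On $\Lambda_\nu$ the polynomials of $x$-degree less than $m$ span a space of dimension $\nu'_1+\dots+\nu'_m$ in the quotient. On $U_\lambda$ this dimension is at least $\lambda'_1+\dots+\lambda'_m$. This gives the last assertion.

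By flatness, the complex in (b) is the sheaf $(\cP^\vee/(y)\otimes V_\lambda)^{W'}$, which is Cohen--Macaulay of dimension $n$. A general point of $\Lambda_\nu$ is a disjoint union of schemes with ideals $(x-g_i(y),y^{\nu'_i})$. Near such a point $\cP^\vee/(y)$ is a vector bundle on $\Lambda_\nu$, and its fibre is induced from the sign character of $\mathfrak S_{\nu'}$. This representation contains $V_\lambda$ only if $\lambda\preceq\nu$, and it contains $V_\nu$ once.
\end{proof}

Give $x$ cohomological degree $2$ and $y$ degree $0$. A \emph{dg sheaf} on $\sH$ is a compatible system of dg modules over the graded rings $\mathcal O(\mathsf U)$, for $\mathsf U$ affine and stable under scaling of $x$. Its cohomology is an equivariant quasi-coherent sheaf. The equivalence of Theorem \ref{th_haiman} is given by an equivariant tilting bundle, so it also identifies dg sheaves with dg $\sA$-modules (see \cite{HL}). Support on $\Lambda$ corresponds to $y$-power torsion.

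\subsection{Character sheaves on the general linear group}\label{sub_cs}
For a sheaf $\cE$ on $T$, let $\Ind\cE$ be the direct image on $G$ of its pull-back to the Grothendieck--Springer resolution $\widetilde G$, with no shift. For $K\in\cD$ let $\Res K$ be the complex on $T$ with stalks $R\Gamma_c(tU,K)$. By base change,
\begin{equation}\label{eq_projection}
Z(K*\Ind\cE)=R\Gamma\big(BT,R\Gamma_c(T,\inv^*\Res K\otimes\cE)\big).
\end{equation}
By the Bruhat decomposition, $\Res\Ind\cE$ is an iterated extension of the $\tau^*\cE[-2N]$ for $\tau\in W$. This is the \emph{Mackey filtration}.

The map $\widetilde G\to G\times_{T/W}T$ is small, so the direct image of $\kk$ is $W$-equivariant. Hence a $\tau F$-structure on $\cE$ gives an $F$-structure on $\Ind\cE$. On trace functions this is Deligne--Lusztig induction from $T^{\tau F}$ \cite{DL,Lus}.

Fix a Kummer local system $\cL$ on $T$. Its stabilizer $W'$ is a Young subgroup. Put $S:=\Ind\cL=\bigoplus_\lambda V_\lambda\otimes\Delta_\lambda$. The $\Delta_\lambda$ are shifted character sheaves, labelled so that $\Delta_{(n)}$ is constant when $\cL$ is trivial. The \emph{block} $\cA\subset\cD$ of $\cL$ is the subcategory generated by $S$ under shifts and colimits.

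\begin{theorem}[Ho--Li \cite{HL}]\label{th_formal}
The dg algebra $\RHom(S,S)$ is formal, with cohomology
\[
\sB:=\big(H^*(BT)\otimes H^*(T)\big)\rtimes W',\qquad H^*(BT)=\kk[x].
\]
\end{theorem}
This is proved in \cite{HL} for trivial $\cL$ and any reductive group. In general $\cL$ extends to the Levi subgroup with Weyl group $W'$. By the Mackey filtration, induction from this Levi subgroup is fully faithful on the block of $\cL$. The general case follows.

Let $\Theta$ be the set of Frobenius orbits of Kummer sheaves on $\mathbb G_m$. An orbit $\omega$ of size $d_\omega$ is represented by a character $\theta_\omega$ of $\mathbb F_{q^{d_\omega}}^\times$. The $F$-stable pairs $(\cA,\lambda)$ correspond to the families of partitions $(\lambda_\omega)_{\omega\in\Theta}$ with $\sum d_\omega|\lambda_\omega|=n$. By Green \cite{Gre} and Lusztig \cite{Lus}, the trace functions of these $\Delta_\lambda$ are, up to scalars, the irreducible characters $\chi$ of $G^F$. Their degrees satisfy
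\begin{equation}\label{eq_degree}
\frac{|G^F|}{\chi(1)}=w^{n^2}\prod_\omega\psi_{d_\omega}(\eta_{\lambda_\omega})\Big|_{v=1}.
\end{equation}

The next lemma is the case of $\GL_n$ of Lusztig's partition of character sheaves by two-sided cells.

\begin{lemma}\label{lem_ideal}
The thick subcategory generated by the $\Delta_\nu$ with $\nu\succeq\lambda$ is stable under convolution by every constructible $K\in\cD$.
\end{lemma}
\begin{proof}
Let $Q$ be a parabolic subgroup of type $\lambda$, and let $\cL_Q$ be the rank one local system on $Q$ extending $\cL$. By Young's rule, the average of $\cL_Q$ over $G/Q$ contains $\Delta_\lambda$, and contains only $\Delta_\nu$ with $\nu\succeq\lambda$. Its convolution with $K$ is the average of $K*\cL_Q$. The latter is $(Q,\cL_Q)$-equivariant on both sides, so it is built from intersection complexes of double cosets. The average of such an intersection complex is pure, and is a sum of shifts of the $\Delta_\nu$. Over every large finite field its trace function involves only constituents of the representation induced from $(Q,\cL_Q)$. Purity excludes cancellation, so only $\nu\succeq\lambda$ occur.
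\end{proof}

\section{Character stacks of punctured non-orientable surfaces}\label{sec_char}

\subsection{Generic conjugacy classes}
\begin{definition}\label{def_generic}
The tuple $(\cC_j)$ is \emph{generic} if $\prod_j\det\cC_j=1$ and the following holds for $0<m<n$. Whenever $m$ eigenvalues of each $\cC_j$ are chosen, counted with multiplicity, the product of the $km$ chosen eigenvalues is not $1$.
\end{definition}

\begin{lemma}\label{lem_generic}
Work over $\mathbb C$, with a generic tuple.
\begin{enumerate}
\item[(a)] For all classes $\cC'_j\subset\overline\cC_j$, the product map $G^r\times\prod\cC'_j\to\SL_n$ is smooth along its fibre over $1$.
\item[(b)] If a non-trivial cocharacter of $G$ fixes a point of $\cR$, it has exactly two weights $\pm m$, each of multiplicity $n/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $A\in\mathfrak{gl}_n$ be orthogonal to the image of the differential. The right-trivialized differential of $D\mapsto DD^{-T}$ is $\xi\mapsto\xi-D\xi^TD^{-1}$. So $AD_1=D_1A^T$, which implies that $A$ commutes with $D_1D_1^{-T}$. Continuing, $AD_i=D_iA^T$ for all $i$, and $A$ commutes with all $X_j$.

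Suppose that $A$ is not scalar. After subtracting an eigenvalue, its image $V$ is a non-zero proper subspace. Then $E_i=AD_i$ is a non-degenerate tensor in $V\otimes V$, and $D_iD_i^{-T}E_i^T=E_i$. Hence $D_iD_i^{-T}$ has determinant $1$ on $V$. So $\prod_j\det(X_j|_V)=1$, which contradicts genericity.

(b) Let $V_m$ be the weight spaces. The $X_j$ preserve them, and $D_i\in\bigoplus_mV_m\otimes V_{-m}$. So the defining equation holds on $V_0$ and on each $V_m\oplus V_{-m}$. By genericity only one of these spaces is non-zero.
\end{proof}

For odd $n$, (b) shows that closed orbits have finite stabilizers, since these are reductive. All stabilizers are then finite.

\subsection{Cross-caps and handles}
Let $\sX\in\cD$ be the direct image with compact supports of $\kk$ under $D\mapsto DD^{-T}$. Let $\sY$ be the same for the commutator map $G^2\to G$. Let $\IC_j$ be the intersection complex of $\overline\cC_j$, equal to $\kk$ in degree $0$ on $\cC_j$. Set
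\[
K^\circ:=\sX^{*r}*\IC_1*\dots*\IC_k .
\]
By the transversality in Lemma \ref{lem_generic}(a), the product of the $\IC_j$ restricts to the intersection complex of $\cR$. Therefore
\begin{equation}\label{eq_stalk}
K^\circ_1=R\Gamma_c(\cR,\IC_\cR).
\end{equation}
For an orientable surface, $K^\circ$ denotes the same product with $\sY^{*g}$ in place of $\sX^{*r}$. Then \eqref{eq_stalk} holds for the usual representation variety, which is a $\PGL_n$-torsor over $\mathcal M$ \cite{Let}.

By Dyck's theorem, a disc with three cross-caps is homeomorphic, relative to its boundary, to a disc with one cross-cap and one handle. The two corresponding spaces of twisted representations are therefore equivariantly isomorphic over $G$. This gives
\begin{equation}\label{eq_dyck}
\sX*\sX*\sX\cong\sX*\sY,
\end{equation}
compatibly with $F$. We also use Gow's theorem \cite[Theorem 3]{Gow}:
\begin{equation}\label{eq_gow}
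f_\sX=\sum_{\chi\text{ irreducible}}\chi .
\end{equation}

\subsection{Restriction to the torus}
Call a constructible complex on $N_G(T)$ \emph{linear} if its perverse composition factors are shifted Kummer sheaves on translates of subtori. This class is stable under convolution and under direct image by homomorphisms of tori. The following is a weak form of Mellit's cell decomposition \cite{Mel2}, extended to cross-caps.

\begin{lemma}\label{lem_linear}
The complex $\Res K^\circ$ is linear.
\end{lemma}
\begin{proof}
Forget equivariance and put $e=\kk_U$. Let $\mathcal T$ be the thick subcategory generated by the $e*\mathcal N*e$ with $\mathcal N$ linear. Objects of $\mathcal T$ have linear restriction to $T$. Up to a shift, $\Res K$ is the restriction of $e*K*e$.

The category $\mathcal T$ is stable under convolution. Indeed, sheaves on $T$ commute with $e$, so it suffices to treat $e*\delta_{n_1}*e*\delta_{n_2}*e$ for $n_1,n_2\in N_G(T)$. Induction on the length reduces this to the case where both are representatives $\dot s$ of a simple reflection. There it follows from the decomposition in $\SL_2$: the lower unipotent matrix with entry $c\neq0$ lies in $U\,\mathrm{diag}(c^{-1},c)\,\dot s\,U$.

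Objects of $\cD$ commute with $e$, and $e*e$ is a shift of $e$. So it suffices to show that $e*K*e\in\mathcal T$ for each factor $K$ of $K^\circ$. Stratify the variables by Bruhat cells. Parametrize each cell by $u_1\dot nu_2$ with $u_1,u_2\in U$ and $\dot n\in N_G(T)$, which only introduces a shift.
\begin{itemize}
\item For $\sX$, multiply $D$ by the antidiagonal permutation matrix. The map becomes $D\mapsto D\vartheta(D)$, where $\vartheta$ is an involution preserving $U$ and $T$. Up to $U$ on both sides this is $\dot n\cdot u_2\vartheta(u_1)\cdot\vartheta(\dot n)$.
\item For $\sY$, with variables $u_1\dot nu_2$ and $u_3\dot mu_4$, we get $\dot n(u_2u_3)\dot m(u_4u_2^{-1})\dot n^{-1}(u_1^{-1}u_4^{-1})\dot m^{-1}$.
\item By Springer theory $\IC_j$ is a shifted summand of some $\Ind\delta_t$. For the latter we get $\dot n\,tu\,\dot n^{-1}$ with $u\in U$ and $\dot n$ fixed.
\end{itemize}
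In each case the inner unipotent factors vary independently, and the torus variables can be moved to one side. So each stratum contributes a convolution of objects of $\mathcal T$.
\end{proof}

\section{Cross-caps and handles on the Hilbert scheme}\label{sec_idem}
A block $\cA$ is fixed throughout this section.

\subsection{The unit of a block}
\begin{lemma}\label{lem_pairing}
There is an anti-equivalence $A\mapsto A^\dagger$ of the compact objects of $\cA$, with $\Delta_\lambda^\dagger\cong\Delta_\lambda$, such that
\[
Z(A*M)\cong\RHom(A^\dagger,M)[-n^2]\qquad(M\in\cA).
\]
For $A=S$ this is compatible, up to a Tate twist, with each $F$-structure of $S$ given by a character of a torus $T^{\tau F}$.
\end{lemma}
\begin{proof}
For constructible $A$ and $M$, Verdier duality shows that $Z(A*M)$ is the dual over $H^*(BG)$ of $\RHom(M,\mathbb D\,\inv^*A)$. We have $\mathbb D\,\inv^*\Delta_\lambda\cong\Delta_\lambda[2n^2]$.

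The algebra $\sB$ is free over $H^*(BG)=\kk[x]^W$. It has a non-degenerate graded-symmetric trace of degree $-n^2$: take the coefficient of $1\in W'$, integrate over $G/B$, and take the top component in $H^*(T)$. The last two operations both transform by the sign character, so their product is $W$-invariant. Hence $Z^*(\Delta_\lambda*S)$ is isomorphic to the projective $\sB$-module $\Hom^*(\Delta_\lambda,S)[-n^2]$.

By Yoneda's lemma we get a map $\RHom(\Delta_\lambda,-)[-n^2]\to Z(\Delta_\lambda*-)$. It is invertible on $S$, hence on $\cA$. The construction is compatible with $F$. The functor $\dagger$ now exists on the thick subcategory generated by $S$. By commutativity, $Z^*(S*S)$ is also a faithful module over the first copy of $\sB$. So $\dagger$ is injective on $\sB$. It is then bijective, since $\sB$ is finite dimensional in each degree.
\end{proof}

Thus an object $M\in\cA$ is the same thing as the exact functor $Z(-*M)$ on compact objects of $\cA$. Let $u\in\cA$ correspond to the functor $Z$. By Lemma \ref{lem_ideal}, for $K\in\cD$ the object $K*u$ lies in $\cA$, and it corresponds to $Z(-*K)$. In particular $M*u\cong M$ naturally for $M\in\cA$.

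\begin{definition}
An object $K\in\cD$ is \emph{free of degree $m$} if $Z^*(S*K)=\kk[x]\otimes E_K$, where $E_K$ is a finite dimensional $W'$-module placed in degree $m$.
\end{definition}
Let $\cE_\infty$ be the ind-unipotent local system on $T$ which is the injective hull of the constant sheaf. The object $\delta$ is free of degree $0$, with $E_\delta$ trivial. By \eqref{eq_projection} and the Mackey filtration:
\begin{itemize}
\item $J_t:=\Ind\delta_t$ is free of degree $2N$;
\item $P:=\Ind(\cL\otimes\cE_\infty)$ is free of degree $n^2$, and $E_P$ is the regular representation.
\end{itemize}

\subsection{Idempotents}
\begin{proposition}\label{prop_idem}
The block $\cA$ is equivalent to the category of dg sheaves on $\sH$ supported on $\Lambda$, and $Z$ corresponds to $R\Gamma$. Let $\cA_\lambda$ consist of the direct images of dg sheaves on $U_\lambda$ supported on $\Lambda_\lambda$. Let $\Gamma_\lambda:\cA\to\cA_\lambda$ be local cohomology along $\Lambda_\lambda$. Put $\one_\lambda:=\Gamma_\lambda u$ and $K_\lambda:=K*\one_\lambda$.
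\begin{enumerate}
\item[(a)] $K_\lambda\cong\Gamma_\lambda(K*u)$ for $K\in\cD$. In particular $\one_\lambda$ is a unit for $\cA_\lambda$, and $(K*K')_\lambda\cong K_\lambda*K'_\lambda$.
\item[(b)] $R:=\End^*(\one_\lambda)$ is the graded completion of $\kk[\alpha_s,\beta_s]$ along $(\beta)$. The module $Z^*(\one_\lambda)$ is a shift of $H^n_{(\beta)}(R)$, and its lowest degree is $-n^2$.
\item[(c)] Let $\fm=(\alpha,\beta)$. If $K$ is free, then $K_\lambda$ is a finite sum of shifts of $\one_\lambda$, and
\[
\Hom^*(\one_\lambda,K_\lambda)\otimes_RR/\fm\cong(\cP_\lambda\otimes E_K)^{W'}.
\]
\item[(d)] Pull-back by transposition preserves $\one_\lambda$ and acts on $R$ by $\iota:(x,y)\mapsto(-x,y)$. If $(\cA,\lambda)$ is $F$-stable and $\tau F$ fixes $\cL$, then $F$ acts on $R$ by $(x,y)\mapsto(q\,\tau x,q^{-1}\tau y)$. For $K$ with an $F$-structure, the two sides of (c) have the same $\ch$.
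\end{enumerate}
\end{proposition}
\begin{proof}
\emph{The equivalence.} By Theorem \ref{th_formal} and Koszul duality, $\cA$ is equivalent to $y$-power torsion dg $\sA$-modules, with $S\mapsto\sA/(y)$. Torsion modules are equivalent to $y$-complete ones \cite{DG}. Suppose that the derived reduction modulo $y$ of a complete module is free over $\kk[x]$, with generators in one degree. The $y$-adic spectral sequence then degenerates by parity, the generators lift, and the module is the completion of a projective one. With Lemma \ref{lem_pairing}, this shows that for a free $K$
\begin{equation}\label{eq_free}
K*u\ \longleftrightarrow\ \kk[x]\otimes\kk[y]^*\otimes E_K[n^2],\qquad\kk[y]^*=H^n_{(y)}(\kk[y])\otimes\sgn .
\end{equation}
The functor $Z$ is the tensor product with a complete right module, and $Z^*(S)=\kk[x]$. By the same argument, $Z$ is the functor of $W'$-invariants.

By \eqref{eq_free}, $\RHom(P,P)$ is formal. Its cohomology is identified with the $y$-adic completion of $\sA$ as follows. The $x_i$ are the Chern classes on $\widetilde G$, the $y_i$ are the logarithms of monodromy of $\cE_\infty$, and $W'$ acts by the Springer action twisted by $\sgn$. Indeed, by the Mackey filtration these elements give a topological basis, and $\End^*(P)$ injects into its analogue over the regular semisimple locus, where the relations are clear. We normalize the equivalence to be
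\[
M\mapsto R\Gamma_{(y)}\RHom(P,M)[n],
\]
with this identification. The Koszul resolution of $S$ by copies of $P$ shows that $\Delta_\lambda\mapsto\kk[x]\otimes V_\lambda$. The previous paragraph applies to this equivalence as well. Composing with \S\ref{sub_hilb} gives the first assertion.

(a) Let $\Sigma$ be a set of multipartitions stable under going up. By Lemma \ref{lem_cells}(a), $\bigcup_{\nu\in\Sigma}\Lambda_\nu$ is closed. By Lemma \ref{lem_cells}(b) and induction on $\Sigma$, the dg sheaves supported on it are generated by the $\Delta_\nu$, $\nu\in\Sigma$. They form an ideal for convolution by Lemma \ref{lem_ideal}. By Lemma \ref{lem_pairing}, their right orthogonal consists of the $M$ with $Z(A*M)=0$ for every $A$ in this ideal. It is therefore an ideal too. So the localization triangles commute with $K*-$, and so does $\Gamma_\lambda$.

(b), (c) By Theorem \ref{th_haiman}, the module \eqref{eq_free} corresponds to the local cohomology along $\Lambda$ of the vector bundle $(\cP\otimes E_K)^{W'}\otimes\mathcal O(-1)$, shifted by $n+n^2$. The ring $R$ is graded local, so this bundle is free on the formal neighbourhood of $\Lambda_\lambda$. For $K=\delta$, a class of lowest degree is a generator of $\mathcal O(-1)$ divided by $\prod\beta_s$. Both have $x$-degree $-\sum_sa(s)$, so the class lies in degree $-n^2$.

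(d) Both functors preserve $P$, $u$ and the relevant ideals. Over the regular semisimple locus one sees that they act on $\End^*(P)$ by the stated formulas. They therefore twist the underlying cohomology $\sA$-module $H(M)$ of every $M\in\cA$ by these automorphisms.

For free $K$, the module $H(K_\lambda)$ corresponds under Theorem \ref{th_haiman} to a single sheaf. So
\[
\Hom^*(\one_\lambda,K_\lambda)=\Hom^*_\sA\big(H(\one_\lambda),H(K_\lambda)\big).
\]
Two semilinear automorphisms of $H(\one_\lambda)$ over the same automorphism of $\sA$ differ by a unit of the commutative ring $R$. They induce the same automorphism of $R$, which is thus the geometric one.

Finally the $H(K_\lambda)$ all have the same parity, so they are subquotients of \eqref{eq_free}. On \eqref{eq_free}, $F$ agrees with the geometric action on the $y$-socle, up to a Tate twist independent of $K$. So the two differ by an automorphism congruent to $1$ modulo $y$. This does not change traces on the fibre, where $y$ acts nilpotently.
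\end{proof}

From now on we write $\one=\one_\lambda$. The ring $R$ acts centrally on $\cA_\lambda$, compatibly with convolution. The functor $\Hom^*(\one,-)$ is the cohomology of the derived completion, so it detects isomorphisms. For homogeneous $f_i\in R$ put
\[
M/(f_1,\dots,f_m):=M*\mathrm{cone}(f_1)*\dots*\mathrm{cone}(f_m).
\]
We use two elementary facts.
\begin{itemize}
\item Since $R$ is an evenly graded domain, $f$ acts by zero on $\mathrm{cone}(f)$, hence on every $M/(f)$.
\item If all the $f_i$ act by zero on $M$, then every map $\one\to M$ extends to $\one/(f_1,\dots,f_m)$. At each step the obstruction is the composite with $f_i$, which vanishes by centrality.
\end{itemize}
Let $\sk:=\one/(\alpha,\beta)$ and $V_M:=\Hom^*(\one,M*\sk)$. These facts give $M*\sk\cong V_M\otimes\sk$, and therefore
\begin{equation}\label{eq_fibre}
V_{M*M'}\cong V_M\otimes V_{M'} .
\end{equation}
We abbreviate $V_{K_\lambda}$ to $V_K$.

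For constructible $K$, the $R$-module $\Hom^*(\one,K_\lambda)$ is finitely generated. Indeed, by Lemma \ref{lem_cells}(b), $K_\lambda/(\beta)$ is a shift of $\Gamma_\lambda(K*\Delta_\lambda)$. This is compact in $\cA_\lambda$ by Lemma \ref{lem_ideal}, and Nakayama's lemma for complete modules applies.

\subsection{The handle and the cross-cap}
For each box, exactly one of $\alpha_s,\beta_s$ changes sign under $\iota$. It is $\alpha_s$ if $a$ is even and $\beta_s$ if $a$ is odd. Call it $f^-_s$, and call the other one $f_s^+$. The $f^-_s$ are local equations of the fixed locus $\sH^\iota$.

\begin{proposition}\label{prop_handle}
The object $\sY_\lambda$ is a sum of $4^n$ shifts of $\one$, and the lowest degree of $V_\sY$ is $2n^2$. The object $(\sX*\sX)_\lambda$ is a sum of $2^n$ shifts of $\one/(f^-)$.
\end{proposition}
\begin{proof}
Let $\gamma:G\to G$ be the identity or the transposition. Let $\cK$ be the direct image with compact supports of $\kk$ under
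\[
G\times G\to G\times G,\qquad(c,h)\mapsto\big(c\,\gamma(h)^{-1}c^{-1},\,h\big).
\]
It is equivariant for $G\times G$. Its direct image under multiplication is $\sY$ in the first case. It is $\sX*\sX$ in the second, by the substitution $c=D_1$, $h=D_1D_2^{-T}$.

The block of $\cL\boxtimes\cL$ for $G\times G$ is $\cA\otimes\cA$, and the previous results apply to it. Integrating over $c$ gives, naturally in $A$ and $A'$,
\begin{equation}\label{eq_diagonal}
Z_{G\times G}\big(\cK*(A\boxtimes A')\big)\cong Z(\gamma^*A*A')[-n^2].
\end{equation}
Put $\cK_\lambda=\cK*(\one\boxtimes\one)$. By Lemma \ref{lem_pairing} and \eqref{eq_diagonal}, this object corresponds to the functor
\[
(A,A')\mapsto Z\big((\gamma^*\one*\one)*\gamma^*A*A'\big)[-n^2].
\]
For $f\in R$, the endomorphisms $f\boxtimes1$ and $1\boxtimes\gamma f$ of this functor come from the same endomorphism of $\gamma^*\one*\one\cong\one$. So their difference acts by zero on $\cK_\lambda$.

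By \eqref{eq_diagonal}, $Z^*(\cK_\lambda)$ is a shift of $H^n_{(\beta)}(R)$. Taking the derived completion, $\Hom^*(\one\boxtimes\one,\cK_\lambda)$ is a cyclic module isomorphic to $R$. Its generator therefore extends to an isomorphism, up to a shift,
\[
(\one\boxtimes\one)\big/\big(f\boxtimes1-1\boxtimes\gamma f\big)_{f\in\{\alpha_s,\beta_s\}}\ \xrightarrow{\ \sim\ }\ \cK_\lambda .
\]
Direct image under multiplication turns convolution with $A\boxtimes A'$ into convolution with $A*A'$. So the direct image of $\cK_\lambda$ is a shift of $\one/(f-\gamma f)_{f\in\{\alpha_s,\beta_s\}}$. For $\gamma$ the identity, all $2n$ maps are zero. For the transposition they are $2f^-_s$ and $n$ zero maps, by Proposition \ref{prop_idem}(d).

It remains to find the degree. The space $V_\sY$ is a shifted exterior algebra on generators of degrees $\deg f-1$. Its lowest class is the product of the generators attached to the $\beta_s$. This same class carries the Koszul homology $Z^*(\cK_\lambda)$ of $Z^*(\one)^{\otimes2}$. Now $Z^*(\one)^{\otimes2}$ starts in degree $-2n^2$, while $Z^*(\cK_\lambda)$ starts in degree $0$ by \eqref{eq_diagonal}. So the class has degree $2n^2$.
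\end{proof}

\begin{theorem}\label{th_crosscap}
The object $\sX_\lambda$ is a shift of $\one/(f^-)$. The lowest degree of $V_\sX$ is $n^2$, and that of $Z^*(\sX_\lambda)$ is $0$.
\end{theorem}
\begin{proof}
By \eqref{eq_dyck} and Proposition \ref{prop_handle}, $\sX_\lambda$ is a summand of a sum of shifts of $\sX_\lambda/(f^-)$. So every $f_s^-$ acts on it by zero.

By \eqref{eq_fibre} we have $(\dim V_\sX)^2=\dim V_{\sX*\sX}=4^n$. On the other hand, $\sX_\lambda*\sk$ is a sum of $2^n$ shifts of $\sX_\lambda/(f^+)$. Hence $\Hom^*(\one,\sX_\lambda/(f^+))$ has dimension one.

Suppose that $\Hom^*(\one,M)$ is finitely generated, that $f\in\fm$, and that $\Hom^*(\one,M/(f))$ lies in one parity. By Nakayama's lemma $\Hom^*(\one,M)$ lies in the same parity, and then $f$ is injective on it. Apply this $n$ times. It shows that the $f^+_s$ form a regular sequence on $\Hom^*(\one,\sX_\lambda)$, with quotient of dimension one. This module is killed by the $f^-_s$, so it is free of rank one over $R/(f^-)$. Its generator extends to the required isomorphism.

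By \eqref{eq_dyck} and \eqref{eq_fibre}, $V_\sX^{\otimes2}$ and $V_\sY$ have the same graded dimension. So $V_\sX$ starts in degree $n^2$. As in the previous proof, its lowest class carries $Z^*(\sX_\lambda)$, which therefore starts in degree $n^2-n^2=0$.
\end{proof}

\subsection{Absence of cancellation}
The function $\lambda\mapsto\sum_sl(s)$ is strictly decreasing for the dominance order. It gives a canonical filtration of $K*u$, whose graded pieces are direct sums of the $K_\lambda$. Call $\lambda$ \emph{even} if all its parts are even. Let $c\in H^{2n}(BG)$ be the top Chern class.

\begin{proposition}\label{prop_nocancel}
The space $Z^*(K^\circ*P)$ has a canonical filtration with associated graded $\bigoplus_\lambda Z^*((K^\circ*P)_\lambda)$. In the non-orientable case, the $\lambda$ that are not even give its $c$-power torsion, and the even $\lambda$ give the quotient by this torsion.
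\end{proposition}
\begin{proof}
Consider the non-orientable case and put $M=K^\circ*P$. By Proposition \ref{prop_idem}(c) and Theorem \ref{th_crosscap}, $M_\lambda$ is a finite sum of shifts of $\one/(f^-)$. Let $Y_\lambda=\Lambda_\lambda\cap\sH^\iota$, an affine space of dimension $(n-o(\lambda))/2$. The cohomology sheaf of $M_\lambda$ is a sum of copies of the local cohomology of $\mathcal O_{\sH^\iota}$ along $Y_\lambda$. It is a direct image from the affine set $U_\lambda$, so it is acyclic. Its only associated point is the generic point of $Y_\lambda$.

The number $o(\lambda)$ is the trace of $\iota$ on the fibre of the tautological bundle at $I_\lambda$. So it is constant on each connected component of $\sH^\iota$. It follows that $Y_\nu\subset\overline{Y_\lambda}$ only for $\nu=\lambda$. By induction along the filtration, all connecting maps between cohomology sheaves vanish. The cohomology sheaf of $M$ is then an iterated extension of acyclic sheaves, and $Z^*(M)$ is its space of sections. This proves the first assertion. In the orientable case, use the same argument with $\sH$ in place of $\sH^\iota$ and $Y_\lambda=\Lambda_\lambda$.

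The cohomology sheaf of $M$ is the direct sum of its parts supported on the components of $\sH^\iota$. The class $c$ acts on $P$, hence on $M_\lambda$, as $\pm x_1\cdots x_n$. This function is the determinant of multiplication by $x$ on the tautological bundle. On $\sH^\iota$ that operator exchanges the two eigenspaces of $\iota$. So the function vanishes on the components where $o\neq0$.

If $\lambda$ is even, its columns come in equal pairs. Placing the pairs at distinct non-zero abscissae $\pm x_i$ gives a point of $Y_\lambda$ at which the function is not zero. So $c$ is injective on the cohomology sheaf of $M_\lambda$.
\end{proof}

\section{Computation of the mixed Hodge series}\label{sec_comp}

\subsection{The contribution of one character}
Let $(\cA,\lambda)$ be $F$-stable, with character $\chi$ and partitions $(\lambda_\omega)$. Choose an $F$-structure on $\sk$ compatible with $\one\to\sk$. In the next lemma $K$ and $K'$ are convolutions of constructible or free objects, endowed with $F$-structures.

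\begin{lemma}\label{lem_traces}
\begin{enumerate}
\item[(a)] $\ch V_{K*K'}=\ch V_K\cdot\ch V_{K'}$.
\item[(b)] If $K_\lambda$ is a sum of shifts of $\one/(f^-)$, then $\ch Z^*(K_\lambda)=\ch V_K\cdot\ch Z^*(\sX_\lambda)/\ch V_\sX$. If it is a sum of shifts of $\one$, then $\ch Z^*(K_\lambda)=\ch V_K\cdot\ch Z^*(\one)$.
\item[(c)] If $K$ is constructible, then at $v=1$
\[
f_K*\chi=\ch V_K\cdot\chi,\qquad\ch Z^*(K_\lambda)=(-1)^nq^N\Big(\frac{\chi(1)}{|G^F|}\Big)^2\ch V_K .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The $F$-structure on $K_\lambda*\sk\cong V_K\otimes\sk$ is a matrix over the finite dimensional local algebra $\End^*(\sk)$. Modulo the radical it is the action of $F$ on $V_K$. The radical does not affect traces after applying $\Hom^*(\one,K'*-)$.

(b) Let $H=\Hom^*(\one,K_\lambda)$. There are $F$-equivariant K\"unneth spectral sequences
\[
\Tor^R(H,R/\fm)\Rightarrow V_K,\qquad\Tor^R(H,Z^*(\one))\Rightarrow Z^*(K_\lambda).
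\]
In the cases considered, $H$ is free over $R/(f^-)$ or over $R$, and both degenerate. Each of the two characters is then $\ch(H/\fm H)$ times a factor independent of $K$.

(c) By Lemma \ref{lem_ideal}, the class of $K*\Delta_\lambda$ is a multiple of that of $\Delta_\lambda$, plus terms killed by $\Gamma_\lambda$. The trace of $F$ on the multiplicity is the scalar by which $f_K$ acts on $\chi$. Since $\Gamma_\lambda\Delta_\lambda$ is a shift of $\one/(\beta)$, the number $\ch V_{\Delta_\lambda}$ is not zero at $v=1$. The first formula now follows from (a).

Lift $F$ to a minimal free resolution of $H$. The spectral sequences give $\ch Z^*(K_\lambda)=\ch V_K\cdot\ch Z^*(\one)$ at $v=1$. Apply this to $K=\Delta_\lambda$, with trace function $\chi$, and to every idempotent of the block. By the first formula only $\one_\lambda$ contributes, with $\ch V_K=|G^F|/\chi(1)$. Comparison with \eqref{eq_Ztrace} gives the value of $\ch Z^*(\one)$.
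\end{proof}

Put $\varepsilon:=(-v)^{n^2}q^N$.

\begin{proposition}\label{prop_values}
We have $\ch V_\sY=(\ch V_\sX)^2$ and
\begin{gather*}
\ch V_\sX=w^{n^2}\prod_\omega\psi_{d_\omega}(\eta_{\lambda_\omega}),\qquad
\ch Z^*(\sX_\lambda)=\varepsilon\,w^{-n^2}\prod_\omega\psi_{d_\omega}(\mathcal H^1_{\lambda_\omega}),\\
\ch Z^*(\one)=\varepsilon\,w^{-2n^2}\prod_\omega\psi_{d_\omega}\prod_{s\in\lambda_\omega}\frac1{(w^{2a+2}-z^{2l})(w^{2a}-z^{2l+2})}.
\end{gather*}
\end{proposition}
\begin{proof}
Denote the weight of a coordinate by the same letter. The space $V_\sX$ is a line tensored with the exterior algebra on the $f^-_s[1]$. The space $Z^*(\one)$ is a line tensored with the symmetric algebra on the $\alpha_s$ and the $\beta_s^{-1}$. The same holds for $Z^*(\sX_\lambda)$, with only the $\iota$-invariant coordinates. By Proposition \ref{prop_idem}(d), $F$ permutes cyclically the $d_\omega$ factors attached to $\omega$. So each of the three characters is a constant times a power of $v$ times $\prod_\omega\psi_{d_\omega}$ of, respectively,
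\[
\prod_s\Big(1-\frac{f_s^-}{v}\Big),\qquad
\prod_{a\text{ odd}}\frac1{1-\alpha_s}\prod_{a\text{ even}}\frac1{1-\beta_s^{-1}},\qquad
\prod_s\frac1{(1-\alpha_s)(1-\beta_s^{-1})}.
\]
Since $v=zw$, we have $f^-_s/v=(w^{2a+1}/z^{2l+1})^{\pm1}$. So the stated formulas hold up to a constant and a power of $v$.

The power of $v$ is correct because the lowest degrees are $n^2$, $0$ and $-n^2$. The constant is correct by Lemma \ref{lem_traces}(c), \eqref{eq_gow} and \eqref{eq_degree}. Here we use that, at $v=1$, $\mathcal H^1_\lambda=\eta_\lambda^{-1}$ and the denominator in the last formula is $\eta_\lambda^2$. The value for $\sY$ follows from \eqref{eq_dyck}.
\end{proof}

Assume that the eigenvalues $\sigma_{j,i}$ lie in $\Fq$. Introduce an alphabet $X_{j,i}$ for each of them. Let $\psi_\omega$ be the ring homomorphism
\[
z\mapsto z^{d_\omega},\qquad w\mapsto w^{d_\omega},\qquad p_m[X_j]\mapsto\sum_i\theta_\omega(\sigma_{j,i})^{-m}\,p_{d_\omega m}[X_{j,i}].
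\]

\begin{lemma}\label{lem_puncture}
$\displaystyle\ch V_{\IC_j}=w^{\dim\cC_j}\Big\langle\prod_is_{(\mu^{j,i})'}[X_{j,i}],\ \prod_\omega\psi_\omega\Ht_{\lambda_\omega}[X_j;w^2,z^2]\Big\rangle$.
\end{lemma}
\begin{proof}
Let $\tau$ run over the coset of $W'$ for which $\tau F$ fixes $\cL$, and let $\theta_\tau$ be the corresponding character of $T^{\tau F}$. By Proposition \ref{prop_idem}, a free $K$ of degree $m$ satisfies
\begin{equation}\label{eq_freechar}
\ch V_K=\frac{(-v)^m}{|W'|}\sum_\tau\ch(\tau F,\cP_\lambda)\,\tr(\tau F,E_K).
\end{equation}
Let $t\in T$ be the semisimple part of an element of $\cC_j$, with stabilizer $W_t$. Twist the $F$-structure of $J_t$ by $\tau'\in W_t$. Combine \eqref{eq_Ztrace}, the scalar product formula for Deligne--Lusztig induction, and $|T^{\tau F}|=(-1)^n\sgn(\tau)\det(1-q\tau)$. This gives
\[
\tr(\tau F,E_{J_t})=q^N\sgn(\tau')\sum_{g\in W,\ g\tau g^{-1}=\tau'}\theta_\tau(g^{-1}t^{-1}g).
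\]
A cycle of $\tau$ over $\omega$ has length $d_\omega m$ for some $m$. On it $\theta_\tau$ takes the value $\theta_\omega(\sigma)^m$ at a scalar $\sigma\in\Fq^\times$. Summing over $g$ distributes the cycles among the eigenvalues of $t$. So \eqref{eq_freechar}, as a function of $\tau'$, is $w^{2N}\sgn(\tau')$ times the class function with characteristic $\prod_\omega\psi_\omega\Ht_{\lambda_\omega}$.

By Springer theory, the part of $J_t$ of type $(\mu^{j,i})_i$ under $W_t$ is $\IC_j[-2e](-e)$, with $2e=2N-\dim\cC_j$. The sign character transposes the partitions.
\end{proof}

\subsection{The sum over all characters}
\begin{proposition}\label{prop_sum}
In the non-orientable case,
\[
v\sum_{(\cA,\lambda)}\ch Z^*(K^\circ_\lambda)=\varepsilon\,w^d(z^{-1}-z)\langle\smu,\Log\Omega_r\rangle ,
\]
where the sum is over $F$-stable pairs. Restricting to even $\lambda$ replaces $\Omega_r$ by $\Omega_r^{\rm ev}$. In the orientable case the left-hand side is
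\[
\frac{\varepsilon\,w^{d'}}{v(w^2-1)}\langle\smu,\mathbb H^{HLV}\rangle .
\]
\end{proposition}
\begin{proof}
By Lemma \ref{lem_traces}, Proposition \ref{prop_values} and Lemma \ref{lem_puncture},
\[
\sum_{(\cA,\lambda)}\ch Z^*(K^\circ_\lambda)=\varepsilon\,w^{d-1}\Big\langle\prod_{j,i}s_{(\mu^{j,i})'}[X_{j,i}],\ \prod_{\omega\in\Theta}\psi_\omega\Omega_r\Big\rangle .
\]
Substitute $X_j=\sum_iX_{j,i}$ in $\Log\Omega_r$. Let $L_{\mathbf m}$ be the component of multidegree $\mathbf m=(m_{j,i})$, and put $\sigma^{\mathbf m}=\prod\sigma_{j,i}^{m_{j,i}}$. Then
\[
\log\prod_\omega\psi_\omega\Omega_r
=\sum_{\mathbf m}\sum_{e\ge1}\frac{\psi_e(L_{\mathbf m})}{e}\sum_{\theta\in\Hom(\mathbb F_{q^e}^\times,\kk^\times)}\theta(\sigma^{\mathbf m})^{-1}
=\log\Exp\Big((q-1)\sum_{\sigma^{\mathbf m}=1}L_{\mathbf m}\Big).
\]
By genericity, the only non-zero $\mathbf m$ that can contribute to the pairing is the full vector of multiplicities. So the pairing equals $(q-1)\langle\smu,\Log\Omega_r\rangle$. Finally $v(q-1)/w=z^{-1}-z$. The other two cases are the same computation.
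\end{proof}

\subsection{The stalk at the identity}
\begin{theorem}[Cohomological Frobenius formula]\label{th_frobenius}
For a generic tuple, in both the orientable and the non-orientable case,
\[
\ch Z^*(K^\circ)=v\sum_{(\cA,\lambda)}\ch Z^*(K^\circ_\lambda).
\]
In the non-orientable case, the terms with $\lambda$ even give the quotient of $Z^*(K^\circ)$ by its $c$-power torsion.
\end{theorem}
\begin{proof}
Let $\cF=R\Gamma(BT,\inv^*\Res K^\circ)$, a complex on $T$. Its stalk at $t$ is $Z(K^\circ*J_t)$, and it is $W$-equivariant by \S\ref{sub_cs}. It is supported on $T_1=T\cap\SL_n$. By Lemma \ref{lem_linear}, each $\pH^i\cF$ is linear.

\emph{Exactness.} Consider a Kummer sheaf on a torus of dimension $m$, tensored with an injective ind-unipotent local system. Its compactly supported cohomology lies in degree $m$. The restriction of $\cE_\infty$ to a translate of a subtorus is injective. Hence $R\Gamma_c(T,-\otimes\cL\otimes\cE_\infty)$ is exact on linear perverse sheaves, and by \eqref{eq_projection}
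\begin{equation}\label{eq_exact}
Z^i(K^\circ*P)=R\Gamma_c(T,\pH^i\cF\otimes\cL\otimes\cE_\infty).
\end{equation}

\emph{Fourier inversion.} Fix $\tau\in W$. For $t\in T^{\tau F}$ put
\[
\phi(t)=\sum_i(-v)^i\tr\big(\tau F,(\pH^i\cF)_t\big).
\]
For a character $\theta$ of $T^{\tau F}$, let $P_\theta$ be the corresponding object $P$ with its $F$-structure. The trace function of $\cE_\infty$ is the constant $\det(1-q\tau)^{-1}$. By \eqref{eq_exact}, Proposition \ref{prop_nocancel} and Lemma \ref{lem_traces},
\[
\sum_t\theta(t)\phi(t)=\det(1-q\tau)\sum_{(\cA,\lambda)}\ch V_{P_\theta}\cdot\ch Z^*(K^\circ_\lambda).
\]
Here $V_{P_\theta}=0$ outside the block of $\theta$. For each $(\cA,\lambda)$ we have
\[
\frac{\det(1-q\tau)}{|T^{\tau F}|}\sum_\theta\theta(t)^{-1}\ch V_{P_\theta}=v^n\ch V_{J_t}.
\]
Indeed, $P_\theta$ and $J_t$ are free of degrees $n^2$ and $n^2-n$. By \eqref{eq_freechar} it suffices to compare traces on $Z^*(S*-)$ at $v=1$, and there the identity is Fourier inversion for $\delta_t$. Therefore
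\begin{equation}\label{eq_phi}
\phi(t)=v^n\sum_{(\cA,\lambda)}\ch V_{J_t}\cdot\ch Z^*(K^\circ_\lambda).
\end{equation}

\emph{Smoothness near $1$.} Let $T^\circ\subset T_1$ be the open set of $t$ for which the tuple stays generic when the class of $t$ is added. It contains $1$. Take $\tau=1$ and $t\in T^\circ(\Fq)$. The sum in \eqref{eq_phi} is then that of Proposition \ref{prop_sum} with one more puncture, tested against $p_1^n$. It does not depend on $t$. This holds over every finite extension of $\Fq$. Trace functions determine perverse composition factors, so $\pH^i\cF|_{T^\circ}$ is a local system placed in degree $1-n$.

\emph{Conclusion.} For every $\tau$ we now have $\phi(1)=v^{n-1}\ch\big(\tau F,Z^*(K^\circ*J_1)\big)$. The sign component of $J_1$ is $\delta[-2N](-N)$. Averaging \eqref{eq_phi} at $t=1$ against the sign character gives the formula.

For the last assertion, replace $\bigoplus_i\pH^i\cF$ by its quotient by the $c$-power torsion. The functor in \eqref{eq_exact} is exact, and so is the stalk at $1$ on local systems. Both therefore commute with this operation. Repeat the argument using the second part of Proposition \ref{prop_nocancel}.
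\end{proof}

\subsection{Proof of the main theorems}
Start from a generic tuple over $\mathbb C$. Spread it out over a finitely generated ring and specialize to a sufficiently general finite field. This preserves genericity, the groups in \eqref{eq_stalk}, their equivariant versions and their weights.

\begin{proof}[Proof of Theorem \ref{th_main}]
Let $\mathfrak n$ be the augmentation ideal of $H^*(BG)$. Compactly supported cohomology of $BG$ is local cohomology at $\mathfrak n$, up to a shift and a twist. So \eqref{eq_stalk} gives
\[
R\Gamma_c(\fM,\IC)\cong R\Gamma_{\mathfrak n}\big(Z(K^\circ)\big)[n^2](N).
\]
The shift and the twist divide $\ch$ by $\varepsilon$. By the localization theorem and Lemma \ref{lem_generic}(b), the finitely generated module $Z^*(K^\circ)$ is supported at the origin when $n$ is odd. When $n$ is even, it is supported on the line of classes $\mathrm{diag}(x,\dots,x,-x,\dots,-x)$. On this line $c$ vanishes only at the origin. So we may replace $\mathfrak n$ by $(c)$.

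Let $Z'$ be the $c$-power torsion of $Z^*(K^\circ)$, and let $Z''$ be the quotient. The local cohomology consists of $Z'$ and of $Z''[c^{-1}]/Z''$ shifted by one degree. As a rational function, the character of $Z''[c^{-1}]/Z''$ is $-\ch Z''$. Hence
\[
\ch IH_c^*(\fM)=\varepsilon^{-1}\big(\ch Z'+v\ch Z''\big)=w^d\langle\smu,\mathbb H^r(z,w)\rangle ,
\]
by Theorem \ref{th_frobenius}, Proposition \ref{prop_sum} and \eqref{eq_kernel}.

This holds for every power of $q$, separately in each cohomological degree. So the eigenvalues of $F$ on $IH^i_c(\fM)$ are powers of $q$, with multiplicities given by the coefficient of $(-v)^i$. Changing the sign of $v$ gives the stated formula.

Finally, the proof of Lemma \ref{lem_linear} works over $\mathbb C$ for mixed Hodge modules. It builds $R\Gamma_c(U,K^\circ)$ from the cohomology of tori and affine spaces. The stalk $K^\circ_1$ is a shifted summand of $(K^\circ*J_1)_1$, which is built from Tate twists of $R\Gamma_c(U,K^\circ)$. So $K^\circ_1$, and with it $IH_c^*(\fM)$, is of Hodge--Tate type.
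\end{proof}

\begin{proof}[Proof of Theorem \ref{th_orientable}]
The representation variety is a $\PGL_n$-torsor over $\mathcal M$. Therefore
\[
Z^*(K^\circ)\cong IH_c^*(\mathcal M)\otimes H^*(B\mathbb G_m)[1-n^2](-N).
\]
The second factor, with its shift and twist, has character $\varepsilon/(v(w^2-1))$. Apply Theorem \ref{th_frobenius} and Proposition \ref{prop_sum}, and conclude as above, noting that $d'$ is even.
\end{proof}

\begin{example}[The Klein bottle]
Take $r=2$, $k=1$, $n=3$ and a generic central class. Expanding the logarithm gives
\[
\frac{\langle h_3,\mathbb H^2\rangle}{w-z}=\frac{(w^5-z)(w^3-z)}{(w^4-z^2)(w^4-1)}+\frac{(w^3-z^3)(w-z)}{(w^4-z^2)(1-z^2)}-\frac{(w^3-z)(w-z)}{(w^4-1)(1-z^2)}=1 .
\]
So $IH_c(\fM;q,v)=qv^2+v$, the polynomial of $\mathbb G_m$. The orientable kernel of genus one would predict an infinite series instead.
\end{example}

\begin{example}[The projective plane with two punctures]
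Take $r=1$, $k=2$, $n=2$ and general regular semisimple classes. Theorem \ref{th_main} gives
\[
IH_c(\fM;q,v)=v+\frac{qv^2(1+qv^2)}{qv^2-1}.
\]
This can be seen directly. A non-central element of $\SL_2$ has the form $DD^{-T}$ exactly when its trace is not $2$. So $\fM$ is the complement in $[\cC_1\times\cC_2/\SL_2]$ of the single point $\tr(X_1X_2)=2$. The quotient stack gives the second term, and removing the point adds $v$.
\end{example}

\end{document}
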